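# $\mathfrak a_e=\mathfrak a_p=\mathfrak a_g$, and consistently $\mathfrak a_e<\mathfrak a$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that maximal eventually different families of functions, maximal eventually different families of permutations and maximal cofinitary groups have the same possible sizes, and we characterize these sizes topologically. In particular $\mathfrak a_e=\mathfrak a_p=\mathfrak a_g\le\mathfrak i$. We then show that $\mathfrak a_e<\mathfrak a$, and hence $\mathfrak a_e<\mathfrak a_v$, is consistent relative to ZFC. Finally, $\mathrm{non}(\mathcal M)=\aleph_1$ implies $\mathfrak a=\mathfrak a_v=\aleph_1$, so this separation cannot occur at $\aleph_1$.

## 1. Introduction

Two functions are *eventually different* if they agree at only finitely many arguments. A group of permutations of $\omega$ is *cofinitary* if its members are pairwise eventually different. An eventually different family in $\omega^\omega$ is *Van Douwen* if every infinite partial function agrees infinitely often with one of its members. We write $\mathfrak a,\mathfrak a_e,\mathfrak a_p,\mathfrak a_g,\mathfrak a_v$ for the least size of, respectively, an infinite maximal almost disjoint (mad) family, a maximal eventually different family in $\omega^\omega$, a maximal eventually different family of permutations, a maximal cofinitary group, and a Van Douwen family.

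**Previous results.** ZFC proves $\mathrm{non}(\mathcal M)\le\mathfrak a_e,\mathfrak a_p,\mathfrak a_g$ [2, 5], so these three cardinals exceed $\mathfrak a$ in the random model. Raghavan [15] proved that Van Douwen families exist. Clearly $\mathfrak a_e\le\mathfrak a_v$. Also $\mathfrak a\le\mathfrak a_v$, since a Van Douwen family together with the columns of $\omega\times\omega$ is mad.

Shelah [18] proved the consistency of $\mathfrak d<\mathfrak a$ by iterating along a template. With this method Brendle [4] obtained $\mathfrak a=\aleph_\omega$, and Fischer and Törnquist [8] showed that each of $\mathfrak a_e,\mathfrak a_p,\mathfrak a_g$ can have countable cofinality. Parametrized diamonds give $\mathfrak a=\aleph_1$ and $\mathfrak a_g=\aleph_1$ [13, 12]. Recently Pelayo-Gómez [14] solved Roitman's problem by proving that $\mathfrak d=\aleph_1$ implies $\mathfrak a=\aleph_1$.

It has remained open whether $\mathfrak a_e=\mathfrak a_p$ [7] and how $\mathfrak a_p$ compares with $\mathfrak a_g$ [6, 11]. Schembecker [16, Questions 1.1–1.4] lists four further problems:

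1. Does ZFC prove $\mathfrak a\le\mathfrak a_e$?
2. Is the set of sizes of maximal eventually different families closed under singular limits?
3. Is this set equal to the set of sizes of Van Douwen families?
4. Is $\mathfrak a_e=\mathfrak a_v$?

The last is a stated motivation for his study of productive families [17]. We settle all of these problems.

**New results.** Call a subset $Z$ of a Polish space *$\kappa$-isolated* if its complement is a union of at most $\kappa$ many $G_\delta$ sets.

**Theorem A.** *For an infinite cardinal $\kappa$ the following are equivalent.*

(a) *There is a maximal eventually different family in $\omega^\omega$ of size $\kappa$.*

(b) *There is a maximal eventually different family of permutations of size $\kappa$.*

(c) *There is a maximal cofinitary group of size $\kappa$.*

(d) *$\mathrm{non}(\mathcal M)\le\kappa$, and there is a $\kappa$-isolated set $Z\subseteq2^\omega$ of size $\kappa$.*

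**Corollary.** *$\mathfrak a_e=\mathfrak a_p=\mathfrak a_g\le\mathfrak i$, where $\mathfrak i$ is the independence number. If $\mathrm{non}(\mathcal M)\le\mathfrak a$, then $\mathfrak a_e\le\mathfrak a$. The set of cardinals described in Theorem A is closed under singular limits.*

**Theorem B.** *Assume GCH. There is a ccc forcing extension in which*
$$\mathfrak a_e=\mathfrak a_p=\mathfrak a_g=\aleph_\omega<\aleph_{\omega+1}=\mathfrak a=\mathfrak a_v=\mathfrak c .$$

**Theorem C.** *If $\mathrm{non}(\mathcal M)=\aleph_1$, then $\mathfrak a=\mathfrak a_e=\mathfrak a_p=\mathfrak a_g=\mathfrak a_v=\aleph_1$. Consequently, $\mathfrak c\le\aleph_2$ implies $\mathfrak a\le\mathrm{non}(\mathcal M)=\mathfrak a_e=\mathfrak a_v$.*

The hypothesis of Theorem C is incomparable with $\mathfrak d=\aleph_1$. We do not decide whether $\mathfrak a_e=\aleph_2<\mathfrak a$ is consistent, nor Vaughan's problem whether $\mathfrak i<\mathfrak a$ is consistent. By the Corollary, every model of $\mathfrak i<\mathfrak a$ satisfies $\mathfrak a_e<\mathfrak a$.

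**Methods.** Theorem A uses the idea behind the Borel constructions of Horowitz and Shelah [9, 10]: start with a continuously parametrized family and overwrite its members on almost disjoint sets. Their constructions need continuum many members. Lemma 2.1 reduces this number to $\kappa$. Theorem B uses Shelah's templates and isomorphism-of-names method [18], following Brendle's treatment [3, 4]. We use a different template and prove what we need about it. Theorem C guesses twice, in the way that [14] dominates twice.

## 2. A catching lemma

Assume $\mathrm{non}(\mathcal M)\le\kappa<\mathfrak c$. Let $K$ be a compact metric space, and let $E\subseteq K$ be $\kappa$-isolated with $|E|\le\kappa$. Let $\Sigma_n$ ($n<\omega$) be disjoint nonempty countable sets. Suppose that each $v\in\Sigma_n$ is assigned an integer $m(v)\ge n$ and a nonempty set $K_v\subseteq K$, and that
$$\sup_{v\in\Sigma_n}\operatorname{diam}K_v\longrightarrow0 .$$
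A *selector* is a function $p$ with infinite domain contained in $\omega$ such that $p(n)\in\Sigma_n$. It *hits* $e\in K$ if $e\in K_{p(n)}$ for infinitely many $n$. It is *sparse* if $m(p(n))<n'$ whenever $n<n'$ are in its domain.

**Lemma 2.1.** *There is a family $\mathcal P$ of at most $\kappa$ sparse selectors with pairwise almost disjoint domains such that:*

1. *no member of $\mathcal P$ hits a point of $E$;*
2. *every total selector that hits no point of $E$ agrees infinitely often with a member of $\mathcal P$.*

*Proof.* We first note the following.

$(*)$ Given at most $\kappa$ nonempty Polish spaces $P_i$, there are nonmeager sets $S_i\subseteq2^\omega\times P_i$ of size at most $\kappa$ such that no real occurs twice as a first coordinate, either within one $S_i$ or in two of them.

Indeed, choose nonmeager sets $N_i\subseteq P_i$ and a nonmeager subgroup of $2^\omega$, all of size at most $\kappa$. As $\kappa<\mathfrak c$, we can choose distinct cosets $H_{i,y}$ of this subgroup for all $i$ and all $y\in N_i$. Then $S_i=\bigcup_{y\in N_i}H_{i,y}\times\{y\}$ is nonmeager by the Kuratowski–Ulam theorem.

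Let $\mathcal G$ consist of the singletons of points of $E$ and of at most $\kappa$ many $G_\delta$ sets with union $K\setminus E$. Write each $G\in\mathcal G$ as a decreasing intersection of open sets $U^G_k$, and put
$$W^G_k=\{v:K_v\subseteq U^G_k\setminus(G\cap E)\}.$$
For $b\in2^\omega$ let $D_b\subseteq\omega$ be the set of codes of initial segments of $b$. Let $\Psi=\prod_n2^n$, where $2^n$ is the set of binary strings of length $n$. For $\psi\in\Psi$ and $b'\in2^\omega$ put
$$D(b,\psi,b')=\{n\in D_b:\psi(n)\subset b'\}.$$
Apply $(*)$ once to obtain $S\subseteq2^\omega\times\Psi$, and once more to obtain sets $S_G\subseteq2^\omega\times\prod_n\Sigma_n$ for $G\in\mathcal G$.

Given $(b,\psi)$, $G$ and $(b',c)$, run the following search. Let $n_k$ be the least $n\in D(b,\psi,b')$ such that $c(n)\in W^G_k$ and, if $k>0$, $n>m(c(n_{k-1}))$. If every $n_k$ exists, the search outputs $c{\restriction}\{n_k:k<\omega\}$. Let $\mathcal P$ consist of the outputs for $(b,\psi)\in S$, $G\in\mathcal G$ and $(b',c)\in S_G$.

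The outputs are sparse. Their domains are almost disjoint, since distinct choices of parameters have either different $b$, or the same $(b,\psi)$ and different $b'$. If an output hit $e\in E$, we would have both $e\in\bigcap_kU^G_k=G$ and $e\notin G\cap E$. This proves (1).

For (2), let $x$ be a total selector hitting no point of $E$, and choose $y_n\in K_{x(n)}$. Consider the pairs $(b,\psi)$ for which there is an infinite $Y\subseteq D_b$ such that

- $(y_n)_{n\in Y}$ converges, and
- every binary string is extended by $\psi(n)$ for some $n\in Y$.

This set of pairs is analytic. Its section at each $b$ is comeager: choose $Y$ by compactness, and note that the second requirement then holds for comeager many $\psi$. So the set is comeager and contains some $(b,\psi)\in S$. Fix a witness $Y$, and fix $G\in\mathcal G$ containing $\lim_{n\in Y}y_n$. Since $|G\cap E|\le1$ and $x$ hits no point of $E$,
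$$\text{for each }k,\quad x(n)\in W^G_k\text{ for almost all }n\in Y.\tag{2.1}$$

For comeager many $b'$ the set $Y\cap D(b,\psi,b')$ is infinite. Fix such a $b'$. If $c$ is eventually equal to $x$, then the search never stops, by (2.1). Whether it selects $n$ depends only on $c{\restriction}(n+1)$. Hence, for each $N$, there is an open dense set of $c$ for which the search selects some $n>N$ with $c(n)=x(n)$.

Thus the Borel set of pairs $(b',c)$ whose output exists and agrees infinitely often with $x$ is comeager. It therefore meets $S_G$. ∎

## 3. Proof of Theorem A

### 3.1. Each of (a), (b), (c) implies (d)

The inequality $\mathrm{non}(\mathcal M)\le\kappa$ is the result of [2, 5] quoted above. The spaces $\omega^\omega$ and $\mathrm{Sym}(\omega)$ embed in $2^\omega$ as $G_\delta$ sets. So it suffices to show that the given maximal family $Z$ is $\kappa$-isolated in its own space.

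In cases (a) and (b), the complement of $Z$ is the union over $f\in Z$ of the $G_\delta$ sets
$$\{g\ne f:g\text{ agrees with }f\text{ infinitely often}\}.$$
In case (c), it is the union of the $G_\delta$ sets
$$\{g:w(g)\neq\mathrm{id}\text{ and }w(g)\text{ has infinitely many fixed points}\},$$
where $w$ ranges over the group words in one variable with coefficients in $Z$.

For the converses fix $Z$ as in (d). If $\kappa=\mathfrak c$, it suffices to extend the unmodified families defined below by Zorn's lemma. So assume $\kappa<\mathfrak c$.

### 3.2. (d) implies (a)

Partition $\omega$ into finite sets $I_n$ with $|I_n|>2^n$. We work with functions from $\omega$ to $2^{<\omega}$. For $z\in Z$ and $a\in I_n$ put $e_z(a)=z{\restriction}n$. These functions are pairwise eventually different.

Apply Lemma 2.1 with $K=2^\omega\sqcup\{\infty\}$, $E=Z$ and $\Sigma_n=I_n\times2^{<\omega}$. For $v=(a,s)\in\Sigma_n$ let $m(v)=n$, and let $K_v$ be the cylinder $[s]$ if $|s|=n$ and $\{\infty\}$ otherwise. Assign the members of $\mathcal P$ to distinct points of $Z$. Write $p_z$ for the selector assigned to $z$, with $p_z=\emptyset$ if there is none.

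Obtain $f_z$ from $e_z$ by setting $f_z(a)=s$ for each $(a,s)\in\operatorname{ran}p_z$. The $f_z$ are pairwise eventually different, because the selectors have almost disjoint domains and hit no point of $Z$.

Let $f:\omega\to2^{<\omega}$. Choose $a_n\in I_n$ so that either $|f(a_n)|\neq n$, or $f$ takes the value $f(a_n)$ at least twice on $I_n$. Put $x(n)=(a_n,f(a_n))$.

If $x$ hits some $z\in Z$, then $f$ and $e_z$ agree at two points of $I_n$ for infinitely many $n$. At most one point of $I_n$ was overwritten, so $f$ agrees infinitely often with $f_z$. Otherwise $x$ agrees infinitely often with some $p_z$, and again $f$ agrees infinitely often with $f_z$. So $\{f_z:z\in Z\}$ is maximal.

### 3.3. (d) implies (b) and (c)

We construct a cofinitary group of size $\kappa$ such that every permutation agrees infinitely often with one of its members. Such a group witnesses both (b) and (c).

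**The unmodified group.** Let $W_n$ be the set of reduced words of length at most $n$ in the free group on $2^n$. Free groups are residually finite. So we can choose finite groups $I_n$, and homomorphisms $\pi_n$ from the free group on $2^n$ into $I_n$, such that $\pi_n$ is injective on $W_n$ and
$$|I_n|>n|W_n|+\sum_{k<n}|I_k|.\tag{3.1}$$
We work on the countable set $\Omega=\bigsqcup_nI_n$ and call the $I_n$ blocks. For a word $w$ over $2^\omega$, let $w{\restriction}n$ be obtained by restricting each letter to $n$. Put
$$e_w(a)=\pi_n(w{\restriction}n)\cdot a\qquad(a\in I_n).$$
If $w$ is reduced and nonempty, then $e_w$ has no fixed point in $I_n$ for large $n$.

**The modification.** Let $K$ be the one-point compactification of the space $\bigsqcup_k(2^\omega\times\{\pm1\})^k$ of all words. Let $E$ be the set of reduced words over $Z$. Its complement consists of $\infty$, the $\kappa$ many unreduced words over $Z$, and the words with a letter outside $Z$. So $E$ is $\kappa$-isolated.

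Let $\Sigma_n=I_n\times\bigcup_{k\ge n}I_k$. For $v=(a,b)\in\Sigma_n$ let $m(v)$ be the index of the block containing $b$. If $b=\pi_n(s)a$ for some $s\in W_n$, necessarily unique, put $K_v=\{w:w{\restriction}n=s\}$, where equality is letter by letter. Otherwise put $K_v=\{\infty\}$. The diameters tend uniformly to zero, since long words are close to $\infty$ and the words of each fixed length form a compact set. For $w\in E$ and all large $n$,
$$w\in K_{(a,b)}\iff b=e_w(a)\qquad\text{for }(a,b)\in\Sigma_n.$$

Apply Lemma 2.1 and index the selectors as $p_z$, as before. Whenever $p_z(n)=(a,b)$, put $a'=e_z^{-1}(b)$ and set
$$g_z(a)=b,\qquad g_z(a')=e_z(a).$$
Call this a *surgery at level $n$*. At all other points let $g_z$ equal $e_z$. By sparseness, different surgeries for the same $z$ involve disjoint sets of blocks, so $g_z$ is a permutation. Extend $z\mapsto g_z$ to a homomorphism $w\mapsto g_w$ on the free group over $Z$.

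The maps $g_z^{\pm1}$ and $e_z^{\pm1}$ differ at no more than two points of each block, and $e_z$ permutes each block. Hence
$$g_w\text{ and }e_w\text{ differ at no more than }2|w|\text{ points of each block.}\tag{3.2}$$

**The group is cofinitary and has size $\kappa$.** It suffices to show that $g_w$ has finitely many fixed points when $w$ is cyclically reduced of length $\ell>0$. Let $Z_0$ be the set of its letters. Choose $N$ so that for all $n\ge N$:

(i) $n\in\operatorname{dom}p_z$ for at most one $z\in Z_0$;

(ii) $e_s$ has no fixed point in $I_n$ if $s$ is a nonempty reduced word over $Z_0$ with $|s|\le\ell+2$;

(iii) if $z\in Z_0$ and $p_z(n)=(a,b)$, then $b\ne e_s(a)$ for all words $s$ over $Z_0$ with $|s|\le\ell+2$.

Consider the graph on $\Omega$ with an edge labelled $z$ from $a$ to $g_z(a)$, for each $z\in Z_0$ and $a\in\Omega$. Call the two edges created by a surgery *new*, and all other edges *old*. Old edges stay within blocks.

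Suppose $g_w$ has infinitely many fixed points. The graph is locally finite, so one of them gives a closed walk of length $\ell$, with cyclically reduced label, that avoids $\bigcup_{k<N}I_k$. Let $I_n$ be the lowest block that this walk visits.

By (ii), the walk uses a new edge with an endpoint in $I_n$. A new edge of level $k$ joins $I_k$ to a block of index at least $k$. So every new edge of the walk that touches $I_n$ has level $n$. By (i), these edges all come from one surgery, say $p_z(n)=(a,b)$. Its two edges join $S=\{a,e_z(a)\}$ to $S'=\{b,a'\}$, and these sets are disjoint by (iii).

Reversing the walk if necessary, we may assume that it crosses a new edge from $S'$ to $S$. Follow it cyclically until just before its next new edge. This gives a path of old edges in $I_n$, with reduced label of length less than $\ell$, from $S$ to $S\cup S'$.

By (iii), the path ends in $S$. It is nonempty, because each point of $S$ lies on just one of the two new edges and the walk does not backtrack. By (ii), it is not closed. So it joins $a$ and $e_z(a)$, and by (ii) again its label is $z^{\pm1}$. It is therefore the $z$-edge from $a$ to $e_z(a)$. But the surgery removed that edge, a contradiction.

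**Maximality.** Let $f$ be a permutation of $\Omega$. By (3.1), more than $n|W_n|$ points $a\in I_n$ satisfy $(a,f(a))\in\Sigma_n$. So we can choose $x(n)=(a_n,f(a_n))\in\Sigma_n$ such that one of the following holds:

- $K_{x(n)}=\{\infty\}$;
- some $s\in W_n$ satisfies $f(a)=\pi_n(s)a$ for more than $n$ points $a\in I_n$, including $a_n$.

If $x$ hits some $w\in E$, then $f$ and $e_w$ agree at more than $n$ points of $I_n$ for infinitely many $n$. By (3.2), $f$ agrees infinitely often with $g_w$. Otherwise $x$ agrees infinitely often with some $p_z$, and so $f$ agrees infinitely often with $g_z$. This proves Theorem A. ∎

### 3.4. Proof of the Corollary

An infinite mad family $Z$ is $|Z|$-isolated, by the argument of §3.1. So $\mathrm{non}(\mathcal M)\le\mathfrak a$ implies $\mathfrak a_e\le\mathfrak a$.

Let $Z$ be a maximal independent family. For a finite $F\subseteq Z$, an atom $B$ of the algebra generated by $F$, and $k<\omega$, consider
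$$\{X\subseteq\omega:X\notin F,\text{ and }B\cap X\subseteq k\text{ or }B\setminus X\subseteq k\}.$$
These $|Z|$ many $G_\delta$ sets have union $\mathcal P(\omega)\setminus Z$. Since $\mathrm{non}(\mathcal M)\le\mathrm{cof}(\mathcal M)\le\mathfrak i$ by [1], we obtain $\mathfrak a_e\le\mathfrak i$.

Finally let $\kappa=\sup_{\alpha<\theta}\kappa_\alpha$ with $\theta\le\kappa_0$, where $Z_\alpha$ witnesses (d) for $\kappa_\alpha$. Choose distinct points $y_\alpha\in Z_0$ for $\alpha<\theta$. The set $\{y_\alpha:\alpha<\theta\}$ is $\kappa_0$-isolated. Hence $\bigcup_{\alpha<\theta}\{y_\alpha\}\times Z_\alpha$ is a $\kappa$-isolated subset of $2^\omega\times2^\omega$ of size $\kappa$. ∎

## 4. The forcing for Theorem B

In §§4–5 assume GCH in $V$, and put $\kappa=\aleph_\omega$ and $\lambda=\kappa^+$.

We add a set $Z$ of $\kappa$ reals, together with $\kappa$ many $G_\delta$ sets whose union is its complement. Each real will depend on only countably many of these sets. This leaves enough symmetry to avoid any $\aleph_n$ members of a purported mad family, inside any set not almost covered by finitely many members. A pseudo-intersection over $n$ then contradicts maximality.

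### 4.1. The template

Fix a linear order $Q$ of size $\lambda$ such that, whenever $Q_0<Q_1$ are possibly empty subsets of size at most $\kappa$, some element lies strictly between them. Such an order exists because $2^\kappa=\lambda$. Let $L$ be the lexicographically ordered set of all sequences
$$(\xi_0,q_0,\dots,\xi_n,q_n),\qquad\omega_3>\xi_0>\dots>\xi_n=0,\quad q_i\in Q.$$
Initial segments of these sequences are called *nodes*. A node is odd or even according to its length. A nonempty even node has at most $\aleph_2$ immediate successors. For a set $B$, let $T(B)$ be the tree consisting of the empty node and all initial segments of members of $B\cap L$.

For $x\in L$ let $\mathcal I_x$ consist of those $B\subseteq L_{<x}$ such that each odd initial segment of $x$ has only finitely many immediate successors in $T(B)$. This family contains the finite subsets of $L_{<x}$, and it is closed under subsets and finite unions. In a forcing extension it is generated by its ground model members.

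If $y<x$, then $\mathcal I_y\subseteq\mathcal I_x$. Indeed, an initial segment of $x$ is either an initial segment of $y$ or has no extension in $L_{<y}$.

Write $B\prec A$ if $B\subseteq A$ and $B\in\mathcal I_x$ for some $x\in A$.

**Lemma 4.1.** *The relation $\prec$ is well-founded.*

*Proof.* Otherwise there are $x_0>x_1>\cdots$ with $\{x_m:m>n\}\in\mathcal I_{x_n}$ for every $n$. We show by induction on $k$ that almost all $x_n$ share an initial segment of length $k$. Given such a segment, it is proper because the $x_n$ are distinct, and the next entries are nonincreasing. If $k$ is even, they are ordinals. If $k$ is odd, they take only finitely many values. In both cases they are eventually constant. This produces an infinite decreasing sequence of ordinals. ∎

Let $L^\eta$ be the set of members of $L$ with first entry below $\eta$. If $x\notin L^\eta$, then $L^\eta\in\mathcal I_x$. Fix a set $C\subseteq L$ of size $\kappa$ that is not contained in any $L^\eta$ with $\eta<\omega_3$.

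### 4.2. The iterands

Take a set $\Lambda$, disjoint from the set of nodes, and a map $O:\Lambda\to[L]^{<\omega}$ such that:

- the value $\emptyset$ is taken exactly $\kappa$ times;
- each finite set that meets $C$ is taken exactly $\lambda$ times;
- no other value is taken.

First add Cohen reals $z_u\in2^\omega$ for $u\in\Lambda$, by the usual forcing $\mathbb C_\Lambda$. Call the resulting model $W$.

In $W$, put $Z_x=\{z_u:x\notin O(u)\}$ for $x\in L$. A condition of $\mathbb H_x$ is a pair $(\tau,a)$, where the *stem* $\tau$ is a finite sequence of binary strings and $a\subseteq Z_x$ is finite. An extension lengthens $\tau$ and enlarges $a$, and no new string may be an initial segment of a member of the old set $a$.

The generic sequence $h_x$ defines the $G_\delta$ set
$$N_x=\{z\in2^\omega:h_x(i)\subset z\text{ for infinitely many }i\}.$$
By density, $N_x$ is disjoint from $Z_x$. It contains every real outside $Z_x$ that belongs to a model over which $h_x$ is generic.

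Hechler forcing $\mathbb D$ consists of pairs $(s,f)\in\omega^{<\omega}\times\omega^\omega$, with stem $s$. Here $(t,g)\le(s,f)$ if $t\supseteq s$, $g\ge f$, and $t(i)\ge f(i)$ for $|s|\le i<|t|$.

### 4.3. The iteration

Work in $W$. We define $\mathbb P_A$ for $A\subseteq L$ by recursion on $\prec$, simultaneously with the proof of Lemma 4.2.

A condition is a finite function $p$ with $\operatorname{dom}p\subseteq A$ and values $p(x)=(r,s,\dot f)$. Here $r\in\mathbb H_x$, $s\in\omega^{<\omega}$, and $\dot f$ is a nice $\mathbb P_B$-name for a member of $\omega^\omega$, for some $B\in\mathcal I_x$ with $B\subseteq A$.

Write $p{\restriction}x$ for $p{\restriction}L_{<x}$. It belongs to $\mathbb P_B$ for all sufficiently large $B\in\mathcal I_x$ contained in $A$. Put $q\le p$ if $\operatorname{dom}q\supseteq\operatorname{dom}p$ and, for every $x\in\operatorname{dom}p$ and all sufficiently large such $B$,
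$$q{\restriction}x\Vdash_{\mathbb P_B}q(x)\le p(x)\text{ in }\mathbb H_x\times\dot{\mathbb D}.$$

We write $\lessdot$ for "is a complete suborder of". A *reduction* of $p$ to a suborder is a condition of the suborder all of whose extensions in that suborder are compatible with $p$. The next lemma is the usual completeness lemma for templates; compare [3].

**Lemma 4.2.** *Let $A,A'\subseteq D\subseteq L$.*

1. *$\mathbb P_D$ is ccc, and $\mathbb P_A\lessdot\mathbb P_D$.*
2. *If $p\in\mathbb P_A$ and $q\in\mathbb P_{A'}$ have a common reduction in $\mathbb P_{A\cap A'}$, then they are compatible in $\mathbb P_D$.*

*Proof.* Assume the lemma for all $B\prec D$. Then the choice of $B$ in the definition of the order is immaterial. So the order is transitive, and $\mathbb P_A$ is a suborder of $\mathbb P_D$. Conditions with the same stems on their common domain are compatible: take unions of the finite sets and maxima of the functions. The $\Delta$-system lemma now gives the ccc.

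Suppose $p,q\in\mathbb P_A$ have a common extension $p'\in\mathbb P_D$. Let $x$ be the largest point of their domains, and take a sufficiently large $B\in\mathcal I_x$ contained in $D$. Then $p'{\restriction}x$ forces that $p{\restriction}x$ and $q{\restriction}x$ are in the generic filter and that $p(x)$ and $q(x)$, if both are defined, are compatible. This statement concerns only the extension by $\mathbb P_{A\cap B}\lessdot\mathbb P_B$. So it is forced by a common extension of $p{\restriction}x$ and $q{\restriction}x$ in $\mathbb P_{A\cap B}$. Adding a value at $x$ shows that $p$ and $q$ are compatible in $\mathbb P_A$.

*Claim. For each $p\in\mathbb P_A$ there is $p^*\in\mathbb P_{A\cap A'}$ such that every $q\le p^*$ in $\mathbb P_{A'}$ is compatible with $p$.*

We may assume $p\ne\emptyset$. Let $x=\max\operatorname{dom}p$ and $p(x)=(r,s,\dot f)$. Choose $B\in\mathcal I_x$, $B\subseteq A$, such that $p{\restriction}x\in\mathbb P_B$ and $\dot f$ is a $\mathbb P_B$-name. Let $\bar p$ be a reduction of $p{\restriction}x$ to $\mathbb P_{B\cap A'}$.

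If $G\subseteq\mathbb P_{B\cap A'}$ is generic and contains $\bar p$, choose in $W[G]$ a decreasing sequence $p{\restriction}x=p_0\ge p_1\ge\cdots$ in the quotient $\mathbb P_B/G$, and a function $f^*$, such that $p_k\Vdash\dot f{\restriction}k=f^*{\restriction}k$. Fix names for these objects. If $x\notin A'$, put $p^*=\bar p$. If $x\in A'$, obtain $p^*$ from $\bar p$ by adding the value $(r,s,\dot f^*)$ at $x$.

Let $q\le p^*$ in $\mathbb P_{A'}$. If $x\in A'$, write $q(x)=(r',t,\dot g)$ and put $k=|t|$. Otherwise put $k=0$. Take a sufficiently large $B'\in\mathcal I_x$ with $B\cap A'\subseteq B'\subseteq A'$. Take a $\mathbb P_{B'}$-generic filter containing $q{\restriction}x$, and let $G$ be its restriction to $\mathbb P_{B\cap B'}=\mathbb P_{B\cap A'}$.

The conditions $p_k$ and $q{\restriction}x$ have a common reduction in $G$. By (2) for $B\cup B'\prec D$, they have a common extension $q'\in\mathbb P_{B\cup B'}$. If $x\in A'$, then $q'$ forces $\dot f(i)\le t(i)$ for $|s|\le i<k$, because $f^*(i)\le t(i)$ for these $i$.

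Extend $q'$ at $x$ by $(r',t,\max(\dot f,\dot g))$ if $x\in A'$, and by $p(x)$ otherwise. Above $x$, copy $q$. The result extends both $p$ and $q$. This proves the Claim.

The Claim with $A=D$ supplies reductions, which completes (1). For (2), let $w$ be a common reduction. Take $p'\le p,w$ in $\mathbb P_A$ and apply the Claim to $p'$. The resulting $p^*$ is compatible with $w$, so there is $w'\le p^*,w$ in $\mathbb P_{A\cap A'}$. There is then $q'\le w',q$ in $\mathbb P_{A'}$, and $q'$ is compatible with $p'$. ∎

Our forcing is $\mathbb C_\Lambda*\dot{\mathbb P}_L$. Write $g(u)=z_u$ for $u\in\Lambda$. For $x\in L$ write $g(x)=(h_x,d_x)$, where $d_x$ is the Hechler real.

As in any such iteration, a condition lies in the generic filter exactly when the generic reals extend its stems and obey its side conditions. By induction on $\prec$, the generic reals therefore generate the Boolean completion. By the ccc, every name for a real is equivalent to one of the form
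$$\Phi(g\circ b),\qquad b:\omega\to\Lambda\cup L,$$
where $b$ and the code of the Borel function $\Phi$ belong to $V$. Any set containing $\operatorname{ran}b$ is said to *support* this name. Conditions likewise have countable supports.

**Lemma 4.3.** *In the extension, $\mathfrak c=\lambda$, $\mathfrak b=\mathrm{non}(\mathcal M)=\aleph_3$, and $\mathfrak a_e\le\kappa$.*

*Proof.* Counting names gives $\mathfrak c=\lambda$. Let $W_\eta$ be the extension of $W$ by $\mathbb P_{L^\eta}$. Any $\aleph_2$ reals lie in a single $W_\eta$ with $\eta<\omega_3$. If $x\notin L^\eta$, then $L^\eta\in\mathcal I_x$. So, by density, $d_x$ is dominating over $W_\eta$, the real $d_x\bmod2$ is Cohen over $W_\eta$, and $h_x$ is $\mathbb H_x$-generic over $W_\eta$. Hence $\aleph_3\le\mathfrak b\le\mathrm{non}(\mathcal M)\le\aleph_3$.

The set $Z=\{z_u:O(u)=\emptyset\}$ has size $\kappa$, and every $N_c$ is disjoint from it. If $O(u)\ne\emptyset$, then $z_u\in N_c$ for any $c\in O(u)\cap C$. If $z\in W_\eta$ is not one of the $z_u$, then $z\in N_c$ for any $c\in C\setminus L^\eta$. Thus $2^\omega\setminus Z=\bigcup_{c\in C}N_c$, and Theorem A applies. ∎

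## 5. Proof of Theorem B

Work in $V$. An *isomorphism* between countable subsets of $\Lambda\cup L$ is a bijection $\pi$ that preserves, in both directions, membership in $\Lambda$, the order of $L$, the relation $x\in O(u)$, and the ideals. The last requirement means that $S\in\mathcal I_x\iff\pi[S]\in\mathcal I_{\pi(x)}$ for all $x$ and $S$ within its domain.

For $b,b':\omega\to\Lambda\cup L$ and a countable $D\subseteq\Lambda\cup L$, write $b\equiv_Db'$ if some isomorphism from $D\cup\operatorname{ran}b$ to $D\cup\operatorname{ran}b'$ fixes $D$ pointwise and sends each $b(i)$ to $b'(i)$.

**Lemma 5.1.** *Suppose $b\equiv_Db'$ and $D$ supports the condition $p$. Then $p$ forces a Borel statement, coded in $V$, about $(g\circ b,g{\restriction}D)$ if and only if it forces the same statement about $(g\circ b',g{\restriction}D)$.*

*Proof.* Let $\pi$ be the isomorphism, and let $A$ and $A'$ be the parts of its domain and range that lie in $L$. For each finite $F\subseteq A$ there are $\lambda$ many $u$ with $O(u)\cap A=F$, since $C\setminus A\ne\emptyset$. The same holds for $A'$. So the part of $\pi$ on $\Lambda$ extends to a permutation $\sigma$ of $\Lambda$ with $O(\sigma u)\cap A'=\pi[O(u)\cap A]$ for all $u$.

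The definition of $\mathbb P_A$ uses only the order on $A$, the traces of the ideals on $A$, and the posets $\mathbb H_x$ for $x\in A$. So $\sigma$ and $\pi$ induce an isomorphism $\mathbb C_\Lambda*\dot{\mathbb P}_A\cong\mathbb C_\Lambda*\dot{\mathbb P}_{A'}$ that matches the generic reals. Both are complete subforcings of the whole forcing. Finally, "$p$ is in the generic filter" is equivalent to a Borel statement about $g{\restriction}D$. ∎

Call $B\subseteq\Lambda\cup L$ *closed* if $O(u)\subseteq B$ for all $u\in B\cap\Lambda$. Every infinite set has a closed superset of the same size.

**Lemma 5.2.** *For $\alpha<\omega_3$ let $b_\alpha:\omega\to\Lambda\cup L$ have closed range $B_\alpha$. Let $U$ be a closed set of size $\kappa$ containing $C$ and every $B_\alpha$. Then there are maps $b^F:\omega\to\Lambda\cup L$, indexed by the nonempty finite sets $F\subseteq C\setminus\bigcup_\alpha B_\alpha$, such that for every countable $D\subseteq U$:*

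1. *if $F\cap D=\emptyset$, then $b^F\equiv_Db_\alpha$ for uncountably many $\alpha$;*
2. *if $F\cap D=F'\cap D$, then $b^F\equiv_Db^{F'}$.*

*Proof.* **Thinning.** Put $T_\alpha=T(B_\alpha)$. By GCH we may thin out to $\aleph_3$ indices and assume the following. The sets $T_\alpha\cup B_\alpha$ form a $\Delta$-system with root $R$. Each map $b_\alpha(n)\mapsto b_\beta(n)$ extends to a bijection between these sets that fixes $R$ pointwise and preserves membership in $\Lambda$, the tree structure, the lexicographic order and the relation $x\in O(u)$.

List the minimal nodes of $T_\alpha\setminus R$ as $t_i{}^\frown v_i^\alpha$, with $t_i\in R$, consistently with these bijections. For fixed $i$ the $\aleph_3$ values $v_i^\alpha$ are distinct. So either $t_i$ is odd and $v_i^\alpha\in Q$, or $t_i$ is empty and $v_i^\alpha\in\omega_3$.

Colour each pair $\alpha<\beta$ by $\{i:v_i^\alpha<v_i^\beta\}$. By the Erdős–Rado relation $\aleph_3\to(\aleph_2)^2_{\aleph_1}$, there is a set $J$ of order type $\omega_1$ on which every map $\alpha\mapsto v_i^\alpha$ is strictly monotone. Let $\alpha_0=\min J$.

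**Definition of $b^F$.** Let $Q_U$ be the set of elements of $Q$ that occur in members of $U\cap L$. For odd $t_i$, choose $v_i^*\in Q\setminus Q_U$ such that:

- for $q\in Q_U$, we have $q<v_i^*$ if and only if $q<v_i^\alpha$ for all large $\alpha\in J$;
- if $t_i=t_j$, then $v_i^*<v_j^*$ if and only if $v_i^{\alpha_0}<v_j^{\alpha_0}$.

This is possible because each monotone sequence determines a cut of $Q_U$, these cuts respect the required order, and each cut contains a copy of the rationals. Choose $q^*\in Q$ below $Q_U$ and below all the $v_i^*$. For empty $t_i$ put $\eta_i=\sup_{\alpha\in J}v_i^\alpha<\omega_3$.

For $y\in B_{\alpha_0}\cap L$ define $y^*\in L$ as follows.

- If $y\in R$, let $y^*=y$.
- If $y$ extends $t_i{}^\frown v_i^{\alpha_0}$ with $t_i$ odd, replace that entry $v_i^{\alpha_0}$ by $v_i^*$.
- If $y$ extends $t_i{}^\frown v_i^{\alpha_0}$ with $t_i$ empty, let $y^*=(\eta_i,q^*)^\frown y$. This is in $L$ because $v_i^{\alpha_0}<\eta_i$.

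In the last two cases $y^*\notin U$. For $u\in(B_{\alpha_0}\cap\Lambda)\setminus R$ choose distinct points $u^F\in\Lambda\setminus U$ with
$$O(u^F)=\{y^*:y\in O(u)\}\cup F.$$
They exist because this set meets $C$. For $u\in R\cap\Lambda$ put $u^F=u$. Obtain $b^F$ from $b_{\alpha_0}$ by the substitutions $y\mapsto y^*$ and $u\mapsto u^F$.

No $y^*$ belongs to $F$, and the $y^*$ do not depend on $F$. This gives (2).

**Proof of (1).** Suppose $F\cap D=\emptyset$. All sufficiently large $\alpha\in J$ satisfy:

(i) $T_\alpha\cup B_\alpha$ meets $T(D)\cup D\cup\bigcup_{u\in D\cap\Lambda}O(u)$ only inside $R$;

(ii) for odd $t_i$, the elements $v_i^\alpha$ and $v_i^*$ compare in the same way with every $Q$-entry of a node in $R\cup T(D)$;

(iii) for empty $t_i$, the interval $[v_i^\alpha,\eta_i)$ contains no $\eta_j$ and no first entry of a node in $R\cup T(D)$.

Fix such an $\alpha$. By (i), the identity on $D$ and the map $b_\alpha(n)\mapsto b^F(n)$ together form a bijection. It preserves the relation $x\in O(u)$. For $u\in B_\alpha$, this follows from closedness, the choice of $u^F$ and $F\cap D=\emptyset$. For $u\in D$, it follows from (i) and $O(u)\subseteq U$.

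On trees, the bijection replaces the part of $T_\alpha$ above each $t_i{}^\frown v_i^\alpha$ by an isomorphic ordered tree. When $t_i$ is odd, this part stays attached to $t_i$. It keeps its position among its siblings, by (ii) and the choice of the $v_j^*$.

Now consider the parts with $t_i$ empty and with a fixed value $\eta_i=\eta$. By (iii), they form a convex block. Everything before the block has first entry below $\eta$, and everything after it has first entry at least $\eta$. The block is reattached above $(\eta,q^*)$, which is the leftmost successor of $(\eta)$ in the new tree. So the order is preserved.

Finally, odd nodes and their immediate successors correspond bijectively under this operation, with one exception: each node $(\eta_i)$ acquires the single extra successor $(\eta_i,q^*)$, and is created if it was absent. One extra successor does not affect whether a node has finitely many successors in a subtree. So the ideals are preserved. ∎

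**There is no mad family of size at most $\kappa$.** Suppose $p_0$ forces that $\langle\dot A_\gamma:\gamma<\nu\rangle$ lists an infinite mad family without repetitions, where $\nu\le\kappa$. Call a set *positive* if it is not almost covered by finitely many $A_\gamma$.

*Claim. For each $n$, $p_0$ forces that every positive set has a positive subset almost disjoint from all $A_\gamma$ with $\gamma<\min(\nu,\omega_n)$.*

Suppose instead that $p\le p_0$ forces that $\dot X$ is a counterexample. The infinite sets of the form $X\cap A_\gamma$ make up an infinite mad family on $X$, so there are at least $\mathfrak b=\aleph_3$ of them. Choose names $\dot X_\alpha$ ($\alpha<\omega_3$) that $p$ forces to be distinct such sets. By the ccc, for each $\gamma$,
$$p\Vdash|\dot X_\alpha\cap\dot A_\gamma|<\omega\quad\text{for all but countably many }\alpha.\tag{5.1}$$
By CH, after thinning out we may write $\dot X_\alpha=\Phi(g\circ b_\alpha)$, with a single Borel function $\Phi$ and with closed ranges $B_\alpha$.

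Let $D_*$ be a countable support of $p$ and $\dot X$. Let $D_\gamma\supseteq D_*$ be a countable support of $\dot A_\gamma$. Apply Lemma 5.2 with a set $U$ containing all these supports, and put $\dot Y_F=\Phi(g\circ b^F)$. The set
$$C'=C\setminus\Bigl(\bigcup_{\alpha<\omega_3}B_\alpha\cup\bigcup_{\gamma<\min(\nu,\omega_n)}D_\gamma\Bigr)$$
has size $\kappa$. For every nonempty finite $F\subseteq C'$, Lemmas 5.1 and 5.2(1) together with (5.1) show that $p$ forces
$$\dot Y_F\in[\dot X]^\omega,\qquad\text{and}\qquad|\dot Y_F\cap\dot A_\gamma|<\omega\ \text{ whenever }F\cap D_\gamma=\emptyset.\tag{5.2}$$

Since $\dot X$ is a counterexample, $p$ forces that $\dot Y_{\{c\}}$ is not positive, for every $c\in C'$. By the ccc there is a countable $\Gamma_c\subseteq\nu$ such that
$$p\Vdash\dot Y_{\{c\}}\text{ is almost covered by finitely many }\dot A_\gamma\text{ with }\gamma\in\Gamma_c.\tag{5.3}$$
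By (5.2), we may assume that $c\in D_\gamma$ for every $\gamma\in\Gamma_c$. Put $E_c=D_*\cup\bigcup_{\gamma\in\Gamma_c}D_\gamma$, a countable set.

Choose distinct $c,c'\in C'$ with $c'\notin E_c$ and $c\notin E_{c'}$. To do so, take $\aleph_1$ candidates for $c$, choose a further point $c'$ outside all their sets $E_c$, and then choose a candidate outside $E_{c'}$. Note that $\Gamma_c\cap\Gamma_{c'}=\emptyset$, since a common member $\gamma$ would give $c\in D_\gamma\subseteq E_{c'}$.

By Lemma 5.2(2),
$$b^{\{c,c'\}}\equiv_{E_c}b^{\{c\}}\qquad\text{and}\qquad b^{\{c,c'\}}\equiv_{E_{c'}}b^{\{c'\}}.$$
By Lemma 5.1 and (5.3), $p$ forces that $\dot Y_{\{c,c'\}}$ is almost covered by finitely many members indexed in $\Gamma_c$, and also by finitely many members indexed in $\Gamma_{c'}$. By almost disjointness it is finite. This contradicts (5.2) and proves the Claim.

In an extension by a generic filter containing $p_0$, the Claim gives positive sets $Y_0\supseteq Y_1\supseteq\cdots$ such that $Y_n$ is almost disjoint from $A_\gamma$ for all $\gamma<\min(\nu,\omega_n)$. An infinite pseudo-intersection of the $Y_n$ is almost disjoint from every $A_\gamma$, a contradiction. Hence $\mathfrak a=\mathfrak a_v=\mathfrak c=\lambda$.

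**The value of $\mathfrak a_e$.** By Lemma 4.3, $\aleph_3\le\mathfrak a_e\le\kappa$. Suppose $p$ forces that the functions $\dot f_\gamma$ ($\gamma<\nu$) are pairwise eventually different, where $\aleph_3\le\nu<\kappa$. Write $\aleph_3$ of these names as $\Phi(g\circ b_\alpha)$ with a single $\Phi$. Apply Lemma 5.2 with $U$ containing countable supports of $p$ and of every $\dot f_\gamma$. Since $\nu<\kappa$, we can choose $F$ disjoint from all these supports. By Lemmas 5.1 and 5.2(1), $p$ forces that $\Phi(g\circ b^F)$ is eventually different from every $\dot f_\gamma$.

So $\mathfrak a_e=\kappa$, and Theorem A gives $\mathfrak a_p=\mathfrak a_g=\kappa$. ∎

## 6. Proof of Theorem C

Assume $\mathrm{non}(\mathcal M)=\aleph_1$. By Theorem A and the inequalities $\mathfrak a,\mathfrak a_e\le\mathfrak a_v$, it suffices to construct a Van Douwen family of size $\aleph_1$. We identify partial functions with their graphs, and write $p\perp q$ if $p\cap q$ is finite.

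For an infinite $X\subseteq\omega$, comeager many partitions $P$ of $\omega$ into finite intervals satisfy $\sup_{I\in P}|X\cap I|=\infty$. So we can fix interval partitions $P_\gamma$ ($\gamma<\omega_1$) such that every infinite $X$ has this property for some $P_\gamma$.

Call a partial function $p$ *$\gamma$-small* if $\sup_{I\in P_\gamma}|\operatorname{dom}p\cap I|<\infty$. The *type* of an infinite partial function is the least $\gamma$ for which it is not $\gamma$-small.

A *$\gamma$-guess* is a sequence $\langle s_k:k\ge1\rangle$ of finite partial functions such that $|s_k|=k$, each $\operatorname{dom}s_k$ lies within one interval of $P_\gamma$, these intervals are strictly increasing, and $\bigcup_ks_k$ has type $\gamma$. The guess *catches* $p$ if $s_k\subseteq p$ for infinitely many $k$.

**Lemma 6.1.** *Let $\gamma<\omega_1$, let $B\subseteq\omega\times\omega$, and let $\mathcal C$ be a countable set of partial functions. There is a family $\mathcal S(\gamma,B,\mathcal C)$ of at most $\aleph_1$ many $\gamma$-guesses such that:*

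1. *the union of each guess is contained in $B$ and is almost disjoint from all members of $\mathcal C$;*
2. *every $p\subseteq B$ of type $\gamma$ that is almost disjoint from all members of $\mathcal C$ is caught by one of the guesses.*

*Proof.* We may assume that some $p$ as in (2) exists. Fix finite or infinite enumerations $\gamma=\{\beta_i\}$ and $\mathcal C=\{c_i\}$. Consider the sequences of $k$-element partial functions $s_k\subseteq B$, with domains in strictly increasing intervals of $P_\gamma$, such that for all applicable $i<k$:

- $s_k\cap c_i=\emptyset$;
- the points of $\operatorname{dom}s_k$ lie in distinct intervals of $P_{\beta_i}$, none of which meets $\operatorname{dom}s_j$ for any $j<k$.

These sequences are $\gamma$-guesses satisfying (1). They are the branches of a countable tree, so they form a Polish space.

Let $p$ be as in (2). Its domain has arbitrarily large intersections with arbitrarily late intervals of $P_\gamma$. Its intersections with the intervals of each $P_{\beta_i}$ are bounded in size. So every finite sequence in the tree can be extended by a term contained in $p$. Thus comeager many branches catch $p$, and any nonmeager set of at most $\aleph_1$ branches is as required. ∎

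List as $\langle B_\xi:\xi<\omega_1\rangle$ the unions of all guesses in the families $\mathcal S(\gamma,\omega\times\omega,\emptyset)$, $\gamma<\omega_1$. Let $\gamma_\xi$ be the type of $B_\xi$.

We define total functions $f_\zeta$ ($\zeta<\omega_1$) by recursion. Once $f_\xi$ is defined, we schedule each guess in
$$\mathcal S_\xi=\mathcal S(\gamma_\xi,B_\xi,\{f_\eta:\eta\le\xi\})$$
as the task of a later stage. Using a partition of $\omega_1$ into $\aleph_1$ unbounded sets, we arrange that each stage has at most one task.

Suppose stage $\zeta$ has the task $\langle s_k\rangle\in\mathcal S_\xi$, and put $\gamma=\gamma_\xi$. Choose a partial function $p_\zeta$, consisting of one point from each $s_k$, such that
$$p_\zeta\perp q\quad\text{for every }\gamma\text{-small }q\in\{B_\eta,p_\eta:\eta<\zeta\}.\tag{6.1}$$
This is possible by diagonalization: there are countably many such $q$, and finitely many of them cover only boundedly many points of the sets $s_k$. Note that $p_\zeta\subseteq B_\xi$, and that $p_\zeta$ is $\beta$-small for every $\beta\le\gamma$. If stage $\zeta$ has no task, put $p_\zeta=\emptyset$.

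In either case, choose a total function $t_\zeta$ almost disjoint from all $B_\eta$ and $f_\eta$ with $\eta<\zeta$. Put
$$f_\zeta=p_\zeta\cup t_\zeta{\restriction}(\omega\setminus\operatorname{dom}p_\zeta).$$

**The family is eventually different.** Let $\eta<\zeta$. Since $t_\zeta\perp f_\eta$, we need only show $p_\zeta\perp f_\eta$. Suppose the task of stage $\zeta$ comes from $\mathcal S_\xi$, and put $\gamma=\gamma_\xi$.

If $\eta\le\xi$, the conclusion holds by the definition of $\mathcal S_\xi$. So let $\xi<\eta$. Then $t_\eta\perp B_\xi$, and hence $t_\eta\perp p_\zeta$. It remains to consider $p_\eta$ when stage $\eta$ has a task, say a $\beta$-guess.

- If $\beta\ge\gamma$, then $p_\eta$ is $\gamma$-small. So $p_\zeta\perp p_\eta$ by (6.1) at stage $\zeta$.
- If $\beta<\gamma$, then $B_\xi$ is $\beta$-small. So $p_\eta\perp B_\xi$ by (6.1) at stage $\eta$, and hence $p_\eta\perp p_\zeta$.

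**The family is Van Douwen.** Suppose an infinite partial function $p$ is almost disjoint from every $f_\zeta$. Let $\gamma$ be its type. Some guess in $\mathcal S(\gamma,\omega\times\omega,\emptyset)$ catches $p$. Let $B_\xi$ be its union. Then $p\cap B_\xi$ has type $\gamma=\gamma_\xi$ and is almost disjoint from all $f_\eta$ with $\eta\le\xi$. So some guess $\langle s_k\rangle\in\mathcal S_\xi$ catches $p\cap B_\xi$.

If this guess is the task of stage $\zeta$, then $f_\zeta$ meets every $s_k$. Hence $f_\zeta\cap p$ is infinite, a contradiction. This proves the first assertion of Theorem C.

For the second assertion, if $\mathfrak c\le\aleph_2$, then either $\mathrm{non}(\mathcal M)=\aleph_1$ or $\mathrm{non}(\mathcal M)=\mathfrak c$. In the latter case use $\mathrm{non}(\mathcal M)\le\mathfrak a_e\le\mathfrak a_v\le\mathfrak c$. ∎
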